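\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cW{\mathcal W}
\def\cR{\mathcal R}
\def\cQ{\mathcal Q}
\def\eps{\varepsilon}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\title[The weak homotopy type of Sobolev spaces]{The weak homotopy type of Sobolev spaces of maps between manifolds}
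\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When $sp<\dim M$, the maps in the Sobolev space $W^{s,p}(M,N)$ may have singularities, and this space differs in topology from the space of continuous maps. Its study was opened by H.~Brezis and Y.~Li. Its path components were determined by F.~Hang and F.~Lin for $s=1$, and by P.~Bousquet for $s<1+1/p$.

We determine the whole weak homotopy type, for closed manifolds and all $s>0$, $p\geq1$ with $1\leq sp<\dim M$. It is that of the space of continuous maps from $M$ to the Postnikov section of $N$ of degree $\lfloor sp\rfloor-1$. The proof deforms a family of Sobolev maps to a family in which every member has a singular set of small polyhedral dimension. Barycentric subdivisions cannot do this. We use pseudo-barycentric subdivisions in a generic and stable position, an idea taken from the work of Chataur, Saralegi-Aranguren and Tanr\'e on intersection homology.
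\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a closed smooth manifold of dimension $m$ and $N\subset\R^\nu$ a closed connected smooth submanifold. For $s>0$ and $1\leq p<\infty$, consider
$$W^{s,p}(M,N)=\{u\in W^{s,p}(M,\R^\nu)\mid u(x)\in N\text{ almost everywhere}\},$$
with the norm topology. If $sp\geq m$, convolution followed by projection on $N$ deforms such maps to smooth ones (cf. \cite{BN}). If $sp<m$, this fails. White showed that a $W^{1,p}$ map nevertheless has a homotopy class on the low-dimensional skeleta of $M$ (\cite{Wh}). Brezis and Li then raised the problem of describing the topology of $W^{1,p}(M,N)$, and conjectured that its set of path components can change only at integer values of $p$ (\cite{BL}).

Hang and Lin proved that conjecture. They identified the components with the homotopy classes of maps on the $(\lfloor p\rfloor-1)$-skeleton of $M$ which extend to the $\lfloor p\rfloor$-skeleton (\cite{HL}). Bousquet extended this description to $0<s<1+1/p$ (\cite{Bo}), and Brezis and Mironescu treated the target $S^1$ for all $s$ (\cite{BM1}). These theorems concern $\pi_0$. To our knowledge, for a general target the higher homotopy groups have not been determined for any $s$, nor the components for $s\geq1+1/p$. Here we determine the weak homotopy type for all $s$.

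\smallskip
Set $d=\lfloor sp\rfloor$. The map $x\mapsto x/|x|$ belongs to $W^{s,p}$ on the unit ball of $\R^j$ exactly when $j\geq d+1$. So the singular sets $\Sigma$ that one expects are those with
\begin{equation}\label{eq:key}
\dim\Sigma\leq\dim M-d-1.
\end{equation}
This is the allowability condition of intersection homology. Indeed, view a map $M\setminus\Sigma\to N$ as a map to the cone on $N$ which sends $\Sigma$ to the apex. Gajer formed a simplicial set from the simplexes satisfying such a condition on every face, the dimension being measured by polyhedra (\cite{Ga}). For a cone, it is a Postnikov section of the link (\cite{CST2,CST3}). We show that Sobolev maps behave in the same way. Let $N\to P_{d-1}N$ be the Postnikov section which keeps the homotopy groups of degree at most $d-1$ and kills the others.

\begin{maintheorem}
If $1\leq sp<m$ and $d=\lfloor sp\rfloor$, then $W^{s,p}(M,N)$ is weakly homotopy equivalent to the space $\Map(M,P_{d-1}N)$ of continuous maps.
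\end{maintheorem}

Thus the weak homotopy type depends only on $\lfloor sp\rfloor$, which is the Brezis--Li conjecture in all degrees and for all orders of differentiability. The homotopy groups vanish from degree $\lfloor sp\rfloor$ on. There are also changes of topology which components do not see. For instance, $W^{1,p}(S^4,S^2)$ is weakly contractible for $p<3$, and weakly equivalent to $\mathbb{CP}^\infty$ for $3\leq p<4$.

\smallskip
Let us explain the difficulty. To regularize one map, one classically keeps it on a generic $d$-skeleton and extends it homogeneously, with singularities on the dual skeleton (\cite{Be,HL}). For a family $(u_z)_{z\in Z}$, no skeleton of $M$ is generic for all $z$, so one has to subdivide $Z\times M$. The dual skeleton of a product subdivision has the right codimension in $Z\times M$, but it violates \eqref{eq:key} on certain slices $\{z\}\times M$. It may even contain them. Control on almost every slice is useless here, since a homotopy must be defined for every value of its parameter.

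Chataur, Saralegi-Aranguren and Tanr\'e met the same obstacle in \cite{CST1}, where barycentric subdivision destroys allowability. Their remedy is to replace the barycentres by nearby points, chosen by induction on dimension and subject to a condition which is both generic and stable. This is the idea on which our proof rests. We need a quantitative form of it, in which the new vertices may also leave their cells, as in Thurston's jiggling (\cite{Th}). Genericity lets us impose an analytic condition on the skeleton together with a geometric one on the dual skeleton (Proposition~\ref{prop:exist}). Stability then gives an estimate on \emph{every} slice (Lemma~\ref{lem:slice}).

Several other ideas are borrowed. Good and bad cells come from Bethuel \cite{Be}, the count of balls of large oscillation from Bourgain, Brezis and Mironescu \cite{BBM}, and smoothing at a variable scale from Bousquet, Ponce and Van Schaftingen \cite{BPVS}. Lemma~\ref{lem:scale} is a continuous analogue of the mesh refinement bound of \cite{BDD}. Particular families in which a singular set sweeps across $M$ occur in min-max theory (\cite{KS}). For a single map, our regularization gives back the density of maps with small singular sets, known from \cite{Be,HL,BPVS,BM3,De}; we do not use that theorem. We prove weak equivalences only, and we do not treat manifolds with boundary.

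\smallskip
\paragraph{\bf Outline of the paper}
Section~\ref{sec:back} gathers the background. Allowable maps are introduced in Section~\ref{sec:allow}. Pseudo-barycentric subdivisions are built in Section~\ref{sec:sub}. They are used in Sections~\ref{sec:skel} and~\ref{sec:reg} to regularize families. The Main Theorem and its consequences are proved in Section~\ref{sec:main}.

\smallskip
\paragraph{\bf Notation}
We write $q=sp$, $d=\lfloor q\rfloor$ and $\cW=W^{s,p}(M,N)$, so that
$$1\leq d\leq q<d+1\leq m.$$
We embed $M$ in $\R^\mu$. We fix a small $t_0\leq1$ such that the nearest point projection $\pr$ on $M$ is a smooth submersion on the closed $3t_0$-neighbourhood of $M$. The closed $t_0$-neighbourhood is $\Omega$. For $x\in M$, the set $B(x,t)$ is the trace on $M$ of the Euclidean ball of radius $t$. We fix $\delta>0$ and a compactly supported smooth map $\Pi\colon\R^\nu\to\R^\nu$ which is the nearest point projection on $N$ within distance $8\delta$ of $N$. The closed unit disc of $\R^k$ is $D$. Positive constants $c,C$ may depend on $M,N,s,p,k$ and on the family under study, but never on a subdivision or on its meshes.

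\section{Some background}\label{sec:back}

\subsection{Sobolev spaces}
The norm $\|\cdot\|$ of $W^{s,p}(M,\R^\nu)$ is defined in a finite atlas by the $L^p$ norms of the derivatives of order at most $\lfloor s\rfloor$ and, if $s\notin\Z$, the Gagliardo seminorms of those of order $\lfloor s\rfloor$. Each integrand involves one or two points of $M$. Hence, if no point lies in more than five of the supports of the functions $v_l$, then
\begin{equation}\label{eq:overlap}
\Big\|\sum_lv_l\Big\|^p\leq C\sum_l\|v_l\|^p.
\end{equation}
We use the composition theorem (\cite{BM2,MS}) and the Gagliardo--Nirenberg inequality (\cite{BM4}) in the following form.

\begin{theorem}\label{thm:known}
Let $\mathcal B\subset W^{s,p}(M,\R^\nu)$ be bounded in $L^\infty$, and give it the $W^{s,p}$ topology.
\begin{enumerate}[\rm(a)]
\item The map $v\mapsto\Pi\circ v$ is continuous from $\mathcal B$ to $W^{s,p}$.
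\item If $(s,p)\neq(1,1)$ and $0<s'\leq s$, then $\mathcal B$ is continuously included in $W^{s',q/s'}$.
\end{enumerate}
\end{theorem}

Fix a smooth probability density $\varphi$ supported in the unit ball of $\R^\mu$. For $0\leq t\leq t_0$, set
$$S_tv(x)=\int\varphi(a)\,v(\pr(x-ta))\,da,\qquad x\in M.$$
This is the restriction to $M$ of a convolution of $v\circ\pr$. It is also an average of compositions of $v$ with diffeomorphisms close to the identity. It therefore has the usual properties.
\begin{enumerate}[(S1)]
\item $S_tv(x)$ is an average of $v$ on $B(x,2t)$, with a density at most $Ct^{-m}$.
\item $|\nabla S_tv|+|\partial_tS_tv|\leq Ct^{-1}\|v\|_{L^\infty}$ and $\|S_tv\|\leq Ct^{-s}\|v\|_{L^p}$.
\item $(t,v)\mapsto S_tv$ is continuous from $[0,t_0]\times W^{s,p}$ to $W^{s,p}$, and $S_0v=v$.
\end{enumerate}

\subsection{Oscillation}
For $B=B(x,t)$, let $v_B$ be the mean of $v$ on $B$, and set
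$$\omega(v;x,t)=|B|^{-2}\int_B\int_B|v(x')-v(x'')|\,dx'dx''.$$
If $v$ takes its values in $N$, then $\dist(v_B,N)\leq\omega(v;x,t)$. If $B(x,t)\subset B'=B(x',t')$ and $t'\leq\Lambda t$, then
\begin{equation}\label{eq:osc}
\omega(v;x,t)+|S_{t/2}v(x)-v_{B'}|\leq C_\Lambda\,\omega(v;x',t').
\end{equation}

\begin{definition}
A \emph{bounded family} is a continuous, compactly supported map $u\colon\R^k\to W^{s,p}(M,\R^\nu)$, $z\mapsto u_z$, whose image is bounded in $L^\infty$.
\end{definition}

\begin{lemma}\label{lem:osc}
Suppose $(s,p)\neq(1,1)$. Let $u$ be a bounded family and $\eps'>0$. For $0<H\leq t_0$, set
$$G_{z,H}(x)=\int_0^H\mathbf 1_{\{\omega(u_z;x,t)>\eps'\}}\,\frac{dt}{t^{q+1}}.$$
Then $\sup_z\int_MG_{z,H}$ is finite and tends to $0$ with $H$.
\end{lemma}

\begin{proof}
Choose $0<s'<\min(s,1)$ and set $p'=q/s'$. By Theorem~\ref{thm:known}, the $u_z$ form a compact subset of $W^{s',p'}$. By Jensen's inequality, the indicator function is at most $Ct^{-2m}\iint_{B(x,t)^2}|u_z(x')-u_z(x'')|^{p'}$. Integration in $x$ and then in $t$ gives
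$$\int_MG_{z,H}\leq C\iint_{|x'-x''|\leq2H}\frac{|u_z(x')-u_z(x'')|^{p'}}{|x'-x''|^{m+q}}\,dx'dx''.$$
The right-hand side is continuous on $W^{s',p'}$ and decreases to $0$ with $H$. We conclude by Dini's theorem.
\end{proof}

\subsection{Homotopy}
We construct $P=P_{d-1}N$ by attaching to $N$ cells of dimension at least $d+1$. Thus the pair $(P,N)$ is $d$-connected and $\pi_iP=0$ for $i\geq d$.

A \emph{lifting problem} for a map $\phi\colon X\to Y$ consists of maps $\alpha\colon\partial D\to X$ and $\gamma\colon D\to Y$ with $\gamma|_{\partial D}=\phi\alpha$. It is \emph{solved} if $\gamma=\phi\alpha'$ for an extension $\alpha'$ of $\alpha$. The map $\phi$ is a weak equivalence if, for all $k\geq0$, every lifting problem is homotopic through lifting problems to a solved one.

We also use Weiss's lemma (\cite{We}, in the form of \cite[Proposition 2.6]{GRW}): \emph{a Serre microfibration with $(d-1)$-connected fibres is a $d$-connected map.} The restriction of a product projection to an open subset is a Serre microfibration.

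\section{Allowable maps}\label{sec:allow}

We use a Lipschitz version of polyhedral dimension. For $\Sigma\subset M$, we write $\dim\Sigma\leq\ell$ if $\Sigma$ lies in the image of a Lipschitz map from a compact $\ell$-dimensional polyhedron to $\R^\mu$.

\begin{definition}
An \emph{allowable map} from $M$ to a space $Y$ is a pair $(g,\Sigma)$, where $\Sigma\subset M$ is a closed set satisfying \eqref{eq:key} and $g\colon M\setminus\Sigma\to Y$ is continuous. These pairs form a space $\cQ(Y)$. Its topology is generated by the sets
$$\{(g,\Sigma)\mid F\cap\Sigma=\emptyset,\ g(F)\subset O\},\qquad F\subset M\text{ compact},\quad O\subset Y\text{ open}.$$
The space $\cR\subset\cW\times\cQ(N)$ of \emph{allowable Sobolev maps} consists of the $(u,(g,\Sigma))$ with $u=g$ almost everywhere. We write its elements $(u,\Sigma)$.
\end{definition}

As $M$ is locally compact, a family $(g_z,\Sigma_z)_{z\in Z}$ is continuous in $\cQ(Y)$ exactly when the set $\Sigma=\bigcup_z\{z\}\times\Sigma_z$ is closed in $Z\times M$ and $(z,x)\mapsto g_z(x)$ is continuous on its complement. The subspace where $\Sigma=\emptyset$ is $\Map(M,Y)$.

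\begin{remark}\label{rem:erase}
If $(z,x)\mapsto g_z(x)$ extends continuously to $Z\times M$, we can \emph{erase} $\Sigma$ by a homotopy. Its singular set is $\Sigma$ at time $0$ and is empty afterwards.
\end{remark}

\begin{proposition}\label{prop:top}
The inclusion $\Map(M,P)\to\cQ(P)$ is a weak equivalence.
\end{proposition}

\begin{proof}
Let $(g,\Sigma)$ be a family over $D$ with $\Sigma_z=\emptyset$ for $z\in\partial D$. Set $O=(D\times M)\setminus\Sigma$. We first show that the inclusion $O\to D\times M$ is $d$-connected.

Let $B\subset M$ be an open geodesic ball of small fixed radius $\iota$, identified with a Euclidean ball. The translations which make a given simplex of dimension at most $d$ meet $\Sigma_z$ form a null set, by \eqref{eq:key}. A piecewise linear null-homotopy in $B$ of a sphere of dimension at most $d-1$ can thus be moved off $\Sigma_z$ by an arbitrarily small translation. So $B\setminus\Sigma_z$ is $(d-1)$-connected. Consider the open set
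$$O'=\{(z,x,x')\in D\times M\times M\mid\dist_M(x,x')<\iota,\ x'\notin\Sigma_z\}.$$
By Weiss's lemma, the projection $(z,x,x')\mapsto(z,x)$ is $d$-connected. The projection $(z,x,x')\mapsto(z,x')$ is an open disc bundle over $O$, so its diagonal section is a homotopy equivalence. The composite of this section with the first projection is the inclusion of $O$, which proves the claim.

Up to homotopy, $D\times M$ is therefore obtained from the manifold $O$ by attaching cells of dimension at least $d+1$. Since $\pi_iP=0$ for $i\geq d$, the map $g$ is homotopic on $O$, relative to $\partial D\times M$, to the restriction of a map $D\times M\to P$. We perform this homotopy and then erase $\Sigma$.
\end{proof}

\section{Pseudo-barycentric subdivisions}\label{sec:sub}

We work in $\R^n=\R^k\times\R\times\R^\mu$, with points $y=(z,\theta,x)$. The variable $z$ is the parameter of a family and $\theta$ is the time of a homotopy. The \emph{slices} are the sets $M_{z,\theta}=\{(z,\theta)\}\times M$. We write $\bar y=\pr(x)$ when this is defined.

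\subsection{Boxes and their subdivision}
A \emph{system of meshes} is a pair of sequences of positive numbers $(\eta_j)_{j\in\Z}$, $(h_j)_{j\in\Z}$, constant for $j\leq0$, such that
$$\eta_{j+1}=\eta_j/2,\qquad h_{j+1}\in\{h_j,h_j/2\}\quad(j\geq0),\qquad\lim_{j\to\infty}h_j=0.$$
The number $h_0$ is always taken small. Let $h(\theta)$ be the piecewise affine function with $h(j)=h_j$.

Tile the \emph{layer} $\{j\leq\theta\leq j+1\}$ by the translates of the box $[0,\eta_j]^k\times[j,j+1]\times[0,h_j]^\mu$ under $\eta_j\Z^k\times0\times h_j\Z^\mu$. The \emph{cells of layer $j$} are the faces of these boxes, the boxes included, which do not lie in $\{\theta=j+1\}$. The cells of all layers are convex and form a regular cell decomposition of $\R^n$. In its barycentric subdivision, we give the barycentre of an $i$-cell the \emph{colour} $i$. Each $n$-simplex has one vertex of each colour. Each vertex lies in at most $n_0$ such simplexes, where $n_0$ depends only on $n$.

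The \emph{normalized coordinates} of layer $j$ are $(z/\eta_j,\theta,x/h_j)$. In them, the simplexes of this layer and of the adjacent ones have finitely many shapes up to translation. A \emph{pseudo-barycentre} of a cell is a point within distance $\gamma_0$ of its barycentre, in the normalized coordinates of its layer. Here $\gamma_0<1/4$ is a small constant depending only on $n$.

Choose a pseudo-barycentre for each cell, and extend the displacement of the vertices affinely on simplexes. On two consecutive layers, the displacement has Lipschitz constant less than $1/2$ in normalized coordinates, if $\gamma_0$ is small. It changes $\theta$ by less than $1/4$. So we obtain a proper injective self-map of $\R^n$, hence a homeomorphism. The image triangulation is a \emph{pseudo-barycentric subdivision}. In normalized coordinates, its $n$-simplexes are uniformly bi-Lipschitz to a standard simplex.

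Let $K$ be the subcomplex coming from the boxes whose centre has its $x$-coordinate within $2t_0$ of $M$. It contains $\R^{k+1}\times\Omega$, and $\bar y$ is defined on it. \emph{The letter $\sigma$ always denotes an $n$-simplex of $K$.} If $\sigma$ comes from a box of layer $j$ with centre $(z,j+\frac12,x)$, we set
$$h_\sigma=h_j,\qquad z_\sigma=z,\qquad x_\sigma=\pr(x).$$
For a vertex $a$, we define $h_a$ and $z_a$ likewise from the layer and the barycentre of its cell. None of these data depends on the pseudo-barycentres.

Let $\lambda_a$ be the barycentric coordinates on $K$, and set $|y-y'|_K=\sum_a|\lambda_a(y)-\lambda_a(y')|$. This distance equals $2$ between points of disjoint simplexes. Let $A$ be the subcomplex spanned by the vertices of colour at most $d$; it is the displaced $d$-skeleton of the cell decomposition. The face $\tau_\sigma=\sigma\cap A$ has dimension $d$, and we give it the Lebesgue measure of mass $1$. Finally, set
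$$\kappa=\sum_{a\in A}\lambda_a,\qquad A^*=\kappa^{-1}(0),\qquad R(y)=\frac1{\kappa(y)}\sum_{a\in A}\lambda_a(y)\,a.$$
The set $A^*$ is the dual skeleton. The retraction $R\colon K\setminus A^*\to A$ preserves each simplex, and has local Lipschitz constant at most $2/\kappa$ for $|\cdot|_K$.

\subsection{Strong general position}

\begin{example}
Suppose $k\geq d+1$ and keep the true barycentres. Let $z$ be the centre of a cube of the grid of side $\eta_0$. Every cell meeting $M_{z,1/2}$ has dimension at least $k$, and every point of this slice lies in a simplex spanned by barycentres of such cells. So the whole slice lies in $A^*$, and $R$ is nowhere defined on it.
\end{example}

\begin{definition}\label{def:sgp}
Let $c_0>0$. Number the barycentric coordinates $\lambda_0,\dots,\lambda_n$ of $\sigma$ by colour. Let $J_\sigma$ be $h_\sigma^m$ times the absolute value of the determinant of the linear part of $(\lambda_0,\dots,\lambda_{m-1})$ on $0\times T_{x_\sigma}M$. The subdivision is in \emph{strong general position}, with constant $c_0$, if $J_\sigma\geq c_0$ for all $\sigma$.
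\end{definition}

The next lemma expresses the stability of this condition.

\begin{lemma}\label{lem:slice}
Suppose that $K$ is in strong general position and that $h_0$ is small in terms of $c_0$. Then, for every slice, $\dim(A^*\cap M_{z,\theta})\leq m-d-1$. Moreover, for every $\sigma$ and every Borel function $\phi\geq0$,
$$\int_{\sigma\cap M_{z,\theta}}\phi(\kappa,R)\,dx\leq Ch_\sigma^m\int_0^1\int_{\tau_\sigma}\phi(t,y)\,t^d\,dy\,dt,$$
where $C$ also depends on $c_0$.
\end{lemma}

\begin{proof}
Write $\lambda=(\lambda_0,\dots,\lambda_{m-1})$. Its linear part has norm at most $C/h_\sigma$ on $\R^\mu$. Since $J_\sigma\geq c_0$, it multiplies lengths in $T_{x_\sigma}M$ by at least $c/h_\sigma$. The set $\sigma\cap M_{z,\theta}$ lies in $B(x_\sigma,Ch_\sigma)$, so its chords make an angle $O(h_0)$ with $T_{x_\sigma}M$. For small $h_0$ we deduce
$$|\lambda(x)-\lambda(x')|\geq c|x-x'|/h_\sigma\quad\text{on }\sigma\cap M_{z,\theta}.$$
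As $d+1\leq m$, the map $\lambda$ sends $A^*\cap\sigma$ into a cube of dimension $m-d-1$. A slice meets finitely many simplexes, so the first assertion follows.

The image by $\lambda$ of the measure of $\sigma\cap M_{z,\theta}$ is at most $Ch_\sigma^m$ times the Lebesgue measure of $[0,1]^m$. Integrate out the last $m-d-1$ coordinates, and write the first $d+1$ as $t$ times the barycentric coordinates of a point $y\in\tau_\sigma$. This gives the inequality.
\end{proof}

\subsection{Existence}
We now use genericity, to meet a geometric and an analytic condition at once.

\begin{proposition}\label{prop:exist}
There are constants $c_0,C$ with the following property. Given a system of meshes and a Borel function $G_\sigma\colon M\to[0,\infty]$ for each $\sigma$, the pseudo-barycentres can be chosen so that $J_\sigma\geq c_0$ and
\begin{equation}\label{eq:generic}
\int_{\tau_\sigma}G_\sigma(\bar y)\,dy\leq Ch_\sigma^{-m}\int_{B(x_\sigma,Ch_\sigma)}G_\sigma\qquad\text{for all }\sigma.
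\end{equation}
\end{proposition}

\begin{proof}
Give the set of positions of each vertex its uniform probability measure. Set $\beta=\frac12(2n_0)^{-n-1}$.

$\bullet$ \emph{First step: one simplex.}
The number $J_\sigma$ vanishes only if the face with colours $m,\dots,n$ is not complementary to $T_{x_\sigma}M$. This is a non-trivial polynomial condition on the vertices, so it has probability $0$. For a fixed shape, $J_\sigma$ is continuous in the vertices and in the $m$-plane. So the probability of $J_\sigma\leq c$ is an upper semicontinuous function of the plane, which decreases to $0$ with $c$. The Grassmannian is compact and there are finitely many shapes. By Dini's theorem, there is thus a uniform $c_0$ for which $J_\sigma<c_0$ has probability at most $\beta/2$.

Next, fix the barycentric coordinates of a point $y\in\tau_\sigma$. One of them is at least $1/(d+1)$. So the $x$-coordinate of $y$ has a law of density at most $Ch_\sigma^{-\mu}$, carried by a ball of radius $Ch_\sigma$. The law of $\bar y$ then has density at most $Ch_\sigma^{-m}$ and is carried by $B(x_\sigma,Ch_\sigma)$. By Fubini's theorem and Markov's inequality, \eqref{eq:generic} fails with probability at most $\beta/2$ if $C$ is large.

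Hence the set $X_\sigma$ of forbidden positions of the vertices of $\sigma$ has probability at most $\beta$.

$\bullet$ \emph{Second step: induction on the colour.}
Suppose that the vertices of colour less than $i$ are placed, and that each $X_\sigma$ has conditional probability at most $(2n_0)^i\beta$. Let $a$ have colour $i$. For each $\sigma\ni a$, the positions of $a$ which raise this conditional probability above $(2n_0)^{i+1}\beta$ have measure at most $1/(2n_0)$. So some position of $a$ suits all $\sigma\ni a$. No simplex has two vertices of colour $i$, so these choices do not interfere.

After the last colour, each conditional probability is $0$ or $1$, and it is at most $1/2$. Every $X_\sigma$ has been avoided.
\end{proof}

\section{A map on the skeleton}\label{sec:skel}

Let $u$ be a bounded family. For $y=(z,\theta,x)\in K$, set
$$V(y)=S_{h(\theta)}u_z(\bar y).$$
This map is far from $N$ where $u_z$ oscillates. In this section we replace it, on $A$, by a map obtained by smoothing at a smaller scale $rh$.

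\begin{proposition}\label{prop:skel}
There are a system of meshes with $h_0,\eta_0$ as small as we wish, a subdivision $K$ in strong general position, a $1$-Lipschitz function $r\colon A\to(0,1]$, a continuous map $f_0\colon A\to\R^\nu$, and a division of the $n$-simplexes into \emph{good} and \emph{bad} ones, with the following properties.
\begin{enumerate}[\rm(i)]
\item On each $\tau_\sigma$, we have $|f_0|\leq C$, and $f_0$ has local Lipschitz constant at most $C/r$ for $|\cdot|_K$.
\item If $u_{z_\sigma}\in\cW$, then $f_0(\tau_\sigma)$ lies within $\delta$ of $N$. If moreover $\sigma$ is good, then $f_0(\tau_\sigma)\cup V(\sigma)$ lies in a ball of radius $\delta$ centred on $N$.
\item Let $I(z,\theta)$ be the set of the $\sigma$ which meet both $M_{z,\theta}$ and a bad simplex. Then
$$\lim_{\theta\to\infty}\ \sup_z\sum_{\sigma\in I(z,\theta)}h_\sigma^{m-q}\int_{\tau_\sigma}r^{-q}=0.$$
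\item If $(z,x)\mapsto u_z(x)$ is continuous near $(z_0,x_0)\in\R^k\times M$, then some neighbourhood of $(z_0,\infty,x_0)$ meets only good simplexes.
\end{enumerate}
\end{proposition}

\subsection{The scale function}
Suppose $(s,p)\neq(1,1)$. Fix a constant $\Lambda\geq8$ such that
\begin{equation}\label{eq:Lambda}
|\bar y-\bar y'|\leq\tfrac14\Lambda h_\sigma|y-y'|_K\qquad\text{for all }\sigma\text{ and }y,y'\in\sigma.
\end{equation}
Let $\eps>0$ be a small number. It will be fixed below, independently of the meshes. We call $(y,t)\in\tau_\sigma\times(0,1]$ \emph{$\sigma$-rough} if
$$\omega(u_{z_\sigma};\bar y,\Lambda th_\sigma)>\eps.$$
The \emph{window} of such a point is the set of the $(y',t')\in\tau_\sigma\times[7t/8,t]$ with $|y-y'|_K\leq t/8$. For these points, $B(\bar y,\Lambda th_\sigma)\subset B(\bar y',2\Lambda t'h_\sigma)$. By \eqref{eq:osc}, there is a fixed multiple $\eps'>0$ of $\eps$ such that
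\begin{equation}\label{eq:window}
\omega(u_{z_\sigma};\bar y',2\Lambda t'h_\sigma)>\eps'\quad\text{on the window.}
\end{equation}
For the moment, take any system of meshes. Choose $K$ by Proposition~\ref{prop:exist}, for the functions $G_\sigma=G_{z_\sigma,2\Lambda h_\sigma}$ of Lemma~\ref{lem:osc}. Set
\begin{equation}\label{eq:E}
E_\sigma=h_\sigma^q\int_{\tau_\sigma}G_\sigma(\bar y)\,dy,\qquad\text{so that}\qquad E_\sigma\leq Ch_\sigma^{q-m}\int_{B(x_\sigma,Ch_\sigma)}G_\sigma.
\end{equation}

\begin{lemma}\label{lem:scale}
There is a $1$-Lipschitz function $r\colon A\to(0,1]$ such that, for every $\sigma$:
\begin{enumerate}[\rm(a)]
\item no point $(y,r(y))$ with $y\in\tau_\sigma$ is $\sigma$-rough;
\item $\int_{\tau_\sigma}r^{-q}\leq1+C\sum_{\sigma'\cap\sigma\neq\emptyset}E_{\sigma'}$;
\item if $r\not\equiv1$ on $\tau_\sigma$, some $\sigma'$ meeting $\sigma$ has a $\sigma'$-rough point and satisfies $E_{\sigma'}\geq c$;
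\item $r\geq\exp(-C_0h_\sigma^{-m})$ on $\tau_\sigma$, for a constant $C_0$ independent of the meshes.
\end{enumerate}
\end{lemma}

\begin{proof}
List the $n$-simplexes in a sequence $(\sigma_i)_{i\geq0}$ in which each occurs infinitely often. Start from $r_0=1$. If the graph of $r_i$ has no $\sigma_i$-rough point, set $r_{i+1}=r_i$. Otherwise choose one, $(y_i,t_i)$, say that the step $i$ is \emph{charged} to $\sigma_i$, and set
$$r_{i+1}=\min(r_i,\ell_i),\qquad\ell_i(y)=t_i/2+|y-y_i|_K.$$
Each $r_i$ is positive and $1$-Lipschitz. The step $i$ changes nothing on the simplexes disjoint from $\sigma_i$.

The windows of two steps $i<j$ charged to the same $\sigma$ are disjoint. Indeed, we have $t_j\leq t_i/2+|y_i-y_j|_K$. If the windows met, then $|y_i-y_j|_K\leq(t_i+t_j)/8$, whence $t_j\leq5t_i/7$. This is incompatible with $t_j\geq7t_i/8$. By \eqref{eq:window}, the window of $(y_i,t_i)$ contributes at least $ct_i^{d-q}$ to $E_\sigma$. Therefore
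\begin{equation}\label{eq:charge}
\sum_{i\text{ charged to }\sigma}t_i^{d-q}\leq CE_\sigma.
\end{equation}
Since $q\geq d$, each term is at least $1$. So each simplex is charged finitely often, and $(r_i)$ is eventually constant on each $\tau_\sigma$. Its limit $r$ satisfies (a) and (c).

For (b), consider a charged step. We have $r_i\leq\ell_i+t_i/2$, because $r_i$ is $1$-Lipschitz and $r_i(y_i)=t_i$. Hence
$$0\leq r_{i+1}^{-q}-r_i^{-q}\leq\ell_i^{-q}-(\ell_i+t_i/2)^{-q}\leq q\,t_i\,\ell_i^{-q-1}.$$
A ball of radius $t$ meets $\tau_\sigma$ in measure at most $Ct^d$, and $q+1>d$. So the integral of the right-hand side on $\tau_\sigma$ is at most $Ct_i^{d-q}$. We sum over the steps charged to simplexes meeting $\sigma$, and apply \eqref{eq:charge}.

For (d), let $y\in\tau_\sigma$ and $t=r(y)$. Then
$$\int_{\tau_\sigma}r^{-q}\geq\int_{\tau_\sigma}(t+|y-y'|_K)^{-d}\,dy'\geq c\log(1/t).$$
By (b), \eqref{eq:E} and Lemma~\ref{lem:osc}, the left-hand side is at most $Ch_\sigma^{-m}$.
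\end{proof}

\subsection{Proof of Proposition~\ref{prop:skel}}
$\bullet$ \emph{The case $(s,p)\neq(1,1)$.}
The family $u$ is uniformly continuous in $L^1$. So we can choose the meshes in such a way that
\begin{equation}\label{eq:mesh}
\|u_z-u_{z'}\|_{L^1}\leq\eps\,\big(h_j\exp(-C_0h_j^{-m})\big)^m\qquad\text{whenever }|z-z'|\leq2n\eta_j.
\end{equation}
Indeed, fix $h_0$, take $\eta_0$ small, and afterwards halve $h_j$ only when $\eta_j$ has become small enough. Take $K$ and $r$ as above. Define
$$U(y,t)=\sum_a\lambda_a(y)\,S_{th_a}u_{z_a}(\bar y),\qquad f_0(y)=U(y,r(y)).$$
Call $\sigma$ good if $r\equiv1$ on $\tau_\sigma$. Property (i) follows from (S2) and \eqref{eq:Lambda}.

For (ii), let $y\in\tau_\sigma$, $t=r(y)$ and $B=B(\bar y,\Lambda th_\sigma)$. By Lemma~\ref{lem:scale}(a), the oscillation of $u_{z_\sigma}$ on $B$ is at most $\eps$. So its mean $e$ on $B$ lies within $\eps$ of $N$. Let $a$ be a vertex of $\sigma$. By \eqref{eq:osc}, the point $S_{th_a}u_{z_\sigma}(\bar y)$ lies within $C\eps$ of $e$. By (S1), Lemma~\ref{lem:scale}(d) and \eqref{eq:mesh}, it also lies within $C\eps$ of $S_{th_a}u_{z_a}(\bar y)$. Thus $|f_0(y)-e|\leq C\eps$.

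If $\sigma$ is good, then $t=1$, and $B$ contains $B(\bar y',4h_\sigma)$ for every $y'\in\sigma$, by \eqref{eq:Lambda}. Since $h_\sigma/4\leq h(\theta)\leq2h_\sigma$ on $\sigma$, the same argument puts $f_0(\tau_\sigma)\cup V(\sigma)$ within $C\eps$ of the single point $e$. The constants in these two paragraphs do not depend on $\eps$. We fix $\eps$ with $(C+1)\eps\leq\delta$, and obtain (ii).

For (iii), let $\sigma\in I(z,\theta)$. By Lemma~\ref{lem:scale}(c), the term $1$ in Lemma~\ref{lem:scale}(b) can be absorbed. This gives $\int_{\tau_\sigma}r^{-q}\leq C\sum E_{\sigma'}$, where $\sigma'$ runs over the simplexes which meet a simplex meeting $\sigma$. As $\sigma$ runs over $I(z,\theta)$, each $\sigma'$ occurs a bounded number of times and $h_{\sigma'}$ is comparable to $h(\theta)$. Moreover, the points $z_{\sigma'}$ take a bounded number of values, and the balls $B(x_{\sigma'},Ch_{\sigma'})$ have bounded overlap. By \eqref{eq:E}, the sum in (iii) is at most
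$$C\sup_{z'}\int_MG_{z',Ch(\theta)}.$$
This tends to $0$ by Lemma~\ref{lem:osc}.

In the situation of (iv), the values of $u$ near $(z_0,x_0)$ lie in a set of diameter $\eps$. So the simplexes close to $(z_0,\infty,x_0)$ have no rough point, and Lemma~\ref{lem:scale}(c) applies.

\smallskip
$\bullet$ \emph{The case $(s,p)=(1,1)$.}
Here $d=1$ and $A$ is a graph. Choose meshes satisfying \eqref{eq:mesh} with $C_0=0$, and any $K$ in strong general position. Set $r=1$. Send each vertex $a$ of $A$ to a point $f_0(a)\in N$ nearest to $U(a,1)$, and each edge to a minimizing geodesic of $N$. Call $\sigma$ bad if some point $(y,1)$ is $\sigma$-rough. Property (i) holds because $N$ is compact and connected. Properties (ii) and (iv) follow as above.

For a bad $\sigma$, the Poincar\'e inequality gives
$$h_\sigma^{m-1}\leq C\int_{B(x_\sigma,Ch_\sigma)}|\nabla u_{z_\sigma}|.$$
Sum this over the bad simplexes which meet a simplex meeting $M_{z,\theta}$. By bounded overlap the sum is bounded, so the union of the corresponding balls has measure $O(h(\theta))$. The functions $|\nabla u_z|$ are equi-integrable. Hence the sum in fact tends to $0$, uniformly in $z$. This is (iii). \hfill$\square$

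\section{Regularization of families}\label{sec:reg}

The map $f_0\circ R$ is only locally Lipschitz off $A^*$. The next lemma turns it into a $W^{s,p}$ map, whatever the value of $s$.

\begin{lemma}\label{lem:smooth}
Let $Y$ be a locally compact metric space and $L\geq1$. Let $\varrho\colon Y\times M\to[0,1]$ be continuous and $L$-Lipschitz in $x$. Suppose that the measure of $\{x\mid\varrho(\zeta,x)\leq t\}$ is $O(t^{d+1})$, locally uniformly in $\zeta\in Y$. Let $g\colon\{\varrho>0\}\to\R^\nu$ be continuous and locally Lipschitz in $x$, with $|g|\leq L$ and $|\nabla_xg|\leq L/\varrho$. Then there is a map $\tilde g\colon Y\times M\to\R^\nu$ such that:
\begin{enumerate}[\rm(a)]
\item $|\tilde g-g|\leq\delta$ on $\{\varrho>0\}$;
\item $\tilde g$ is continuous off $\{\varrho=0\}\cap\overline{\{g\neq0\}}$, and $\tilde g(\zeta,x)=0$ if $g(\zeta,\cdot)$ vanishes on $B(x,\varrho(\zeta,x))$;
\item $\zeta\mapsto\tilde g(\zeta,\cdot)$ is continuous in $W^{s,p}$, and
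$$\|\tilde g(\zeta,\cdot)\|^p\leq C_L\int_{\{g(\zeta,\cdot)\neq0\}}\varrho(\zeta,x)^{-q}\,dx.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $\psi\geq0$, supported in $[1/2,2]$, with $\sum_{l\geq0}\psi(2^lt)=1$ for $0<t\leq1$. The map $g_l=\psi(2^l\varrho)g$, extended by $0$, is continuous and is $C_L2^l$-Lipschitz in $x$. For a small number $b\leq\min(t_0,1/(8L))$, set
$$\tilde g_l=S_{b2^{-l}}\,g_l,\qquad\tilde g=\sum_{l\geq0}\tilde g_l.$$
The support of $\tilde g_l$ lies in $\{2^{-l-2}\leq\varrho\leq2^{-l+2}\}$, so no point lies in more than five supports. By (S1), we have $|\tilde g_l-g_l|\leq C_Lb$. This gives (a) for small $b$.

The sum is locally finite outside the closed set named in (b). Its value at $x$ only involves the values of $g$ on $B(x,8b\varrho(\zeta,x))$. This gives (b).

By \eqref{eq:overlap} and (S2), on each slice we have
$$\Big\|\sum_{l\geq l_0}\tilde g_l\Big\|^p\leq C_L\sum_{l\geq l_0}2^{lq}\,\big|\{g\neq0,\ 2^{-l-1}\leq\varrho\leq2^{-l+1}\}\big|.$$
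For $l_0=0$, this yields the inequality in (c). The right-hand side is also $O(2^{l_0(q-d-1)})$, locally uniformly in $\zeta$. Since $q<d+1$, the series converges locally uniformly in $W^{s,p}$. Each of its terms depends continuously on $\zeta$, by (S2).
\end{proof}

\begin{theorem}\label{thm:reg}
Let $u$ be a bounded family and $Z\subset\R^k$ a compact set such that $u_z\in\cW$ for $z$ near $Z$. Take $K$ and $f_0$ from Proposition~\ref{prop:skel}, with $\eta_0$ small. Then there is a continuous map $w\colon Z\times[0,\infty]\to\cW$, with $w_{z,\infty}=u_z$, which has the following properties.
\begin{enumerate}[\rm(a)]
\item Over $Z\times[0,\infty)$, it has a continuous lift $(w,\Sigma)$ to $\cR$.
\item Suppose that $u$ has a continuous lift to $\cR$ over an open set $Z_0\subset\R^k$. Then the two lifts together are continuous on $(Z\cap Z_0)\times[0,\infty]$.
\item For $z\in Z$, we have $\Sigma_{z,0}=A^*\cap M_{z,0}$, and $|w-\Pi\circ f_0\circ R|\leq4\delta$ on $M_{z,0}\setminus A^*$.
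\end{enumerate}
\end{theorem}

\begin{proof}
Declare all the simplexes of the layers $j\leq1$ to be bad. This does not affect Proposition~\ref{prop:skel}. Let $\chi\colon K\to[0,1]$ be affine on simplexes, equal to $1$ at the vertices of bad simplexes and to $0$ at the other vertices. On $Z\times[0,\infty)\times M$, set
$$\varrho=h(\theta)\cdot\kappa\cdot(r\circ R),\qquad g=\chi\cdot(f_0\circ R-V),$$
with $\varrho=0$ on $A^*$.

We check the hypotheses of Lemma~\ref{lem:smooth}. On a slice, the distance $|\cdot|_K$ is locally at most $C/h(\theta)$ times the distance of $M$. The function $\kappa\cdot(r\circ R)$ is $3$-Lipschitz on each simplex. So $\varrho$ is $C$-Lipschitz in $x$. By Proposition~\ref{prop:skel}(i), we have $|\nabla_x(f_0\circ R)|\leq C/\varrho$. Also $|\nabla_xV|+|\nabla_x\chi|\leq C/h(\theta)\leq C/\varrho$. Finally, $r$ is locally bounded below, so Lemma~\ref{lem:slice} gives the bound on the measure of $\{\varrho\leq t\}$. We obtain $\tilde g$, and we define
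$$w=\Pi\circ(V+\tilde g),\qquad\Sigma=A^*\cap\supp\chi.$$

The map $V+g=(1-\chi)V+\chi\,f_0\circ R$ equals $f_0\circ R$ on the bad simplexes. By Proposition~\ref{prop:skel}(ii), it lies within $\delta$ of $N$ on both good and bad simplexes. So $V+\tilde g$ lies within $2\delta$ of $N$ off $A^*$, and by continuity off $\Sigma$. Hence $w$ takes its values in $N$ off $\Sigma$. Assertion (a) now follows from (S3), Theorem~\ref{thm:known}(a), and Lemmas~\ref{lem:slice} and~\ref{lem:smooth}. Assertion (c) holds because $\chi=1$ for $\theta=0$.

We turn to continuity at $\theta=\infty$. By Lemmas~\ref{lem:smooth}(c) and~\ref{lem:slice},
$$\|\tilde g_{z,\theta}\|^p\leq C\sum_{\sigma\in I(z,\theta)}\int_{\sigma\cap M_{z,\theta}}\varrho^{-q}
\leq C\int_0^1t^{d-q}\,dt\sum_{\sigma\in I(z,\theta)}h_\sigma^{m-q}\int_{\tau_\sigma}r^{-q}.$$
The integral in $t$ is finite because $q<d+1$. The sum tends to $0$ uniformly in $z$, by Proposition~\ref{prop:skel}(iii). With (S3), this shows that $V+\tilde g$ extends continuously in $W^{s,p}$ by $u$ at $\theta=\infty$. By Theorem~\ref{thm:known}(a), so does $w$.

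For (b), let $z_0\in Z\cap Z_0$, and let $x_0$ lie outside the singular set of the given lift of $u_{z_0}$. By Proposition~\ref{prop:skel}(iv), the function $\chi$ vanishes near $(z_0,\infty,x_0)$. So does $\tilde g$, by Lemma~\ref{lem:smooth}(b) and the bound $\varrho\leq h(\theta)$. Near this point, $\Sigma$ is therefore empty and $w=\Pi\circ V$, which extends continuously by $u$. Thus the total singular set is closed, and $w$ is continuous on its complement.
\end{proof}

\section{Sobolev maps are maps to a Postnikov section}\label{sec:main}

\subsection{Proof of the Main Theorem}
Here is the precise statement.

\begin{theorem}\label{thm:main}
For $1\leq sp<m$, the three canonical maps
$$W^{s,p}(M,N)\longleftarrow\cR\longrightarrow\cQ(P)\longleftarrow\Map(M,P)$$
are weak homotopy equivalences.
\end{theorem}

\begin{proof}
The last map was treated in Proposition~\ref{prop:top}.

\smallskip
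$\bullet$ \emph{First step: the map $\cR\to\cW$.}
Take a lifting problem $(\alpha,u)$. After a radial reparametrization, we may assume that $u$ is defined on $\R^k$ and is constant along rays for $|z|\geq1/2$. There it has a lift, given by $\alpha$. Multiplying by a cut-off function of $z$, equal to $1$ for $|z|\leq2$, we get a bounded family. Theorem~\ref{thm:reg}, with $Z=D$ and $Z_0=\{1/2<|z|<2\}$, gives a homotopy of lifting problems. At $\theta=0$, the problem is solved.

\smallskip
$\bullet$ \emph{Second step: preparing a lifting problem for $\cR\to\cQ(P)$.}
Let $(\alpha,\gamma)$ be such a problem. Extend $\alpha$ radially to $\{1/2\leq|z|\leq2\}$. With a cut-off function, extend the underlying Sobolev maps to a bounded family. (If $k=0$, take the zero family.) Apply Theorem~\ref{thm:reg} with $Z=\{3/4\leq|z|\leq5/4\}$. By the homotopy extension property, we may assume that
$$\alpha(z)=(w_{z,0},A^*\cap M_{z,0})\qquad\text{for }z\in\partial D.$$

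Identify $D\times M$ with $D\times\{0\}\times M\subset\R^n$, and set
$$T=Z\times[-3,3]\times\Omega,\qquad T'=\{|z|\leq5/4\}\times[-3,3]\times\Omega.$$
Let $K'$ and $K''$ be the unions of the $n$-simplexes which meet $D\times M$ and $\partial D\times M$ respectively. For small $h_0,\eta_0$, we have $K'\subset T'$ and $K''\subset T$. Moreover, $f=\Pi\circ f_0$ maps into $N$ the $d$-skeleton of every displaced box meeting $T$. Since $\pi_iP=0$ for $i\geq d$, it extends cell by cell over these boxes. This gives $F\colon T\to P$, equal to $f$ on $A\cap T$.

Define a homotopy $\Gamma$ in $\cQ(P)$, from $\alpha$ to the family $F|_{\partial D\times M}$, by three successive operations:
\begin{equation}\label{eq:Gamma}
\Pi\big((1-t)w+t\,f\circ R\big),\qquad y\mapsto F\big((1-t)R(y)+ty\big),\qquad\text{erase }A^*.
\end{equation}
In the first two, $t$ runs from $0$ to $1$ and the singular set is $A^*$. By Proposition~\ref{prop:top}, the map $\gamma$ is homotopic, relative to $\partial D$, to the union of $\Gamma$ and of a family $\gamma'\colon D\times M\to P$ without singularities, which extends $F|_{\partial D\times M}$.

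\smallskip
$\bullet$ \emph{Third step: solving it.}
The inclusion $(D\times M,\partial D\times M)\to(T',T)$ is a homotopy equivalence of pairs. So $F$ extends to a map $F'\colon T'\to P$ whose restriction to $D\times M$ is homotopic to $\gamma'$, relative to $\partial D\times M$. Now $(P,N)$ is $d$-connected and $\dim A=d$. So we can deform $F'|_{K'}$, relative to $K''$, until its restriction $f'$ to $A\cap K'$ takes its values in $N$. Since $f$ is Lipschitz on $A\cap K''$, we can make $f'$ Lipschitz by a further small deformation, again relative to $K''$.

Apply Lemma~\ref{lem:smooth} on $D\times M$, with $g=f'\circ R$, $\varrho=\kappa$ and $L$ large. Its hypothesis on measures holds by Lemma~\ref{lem:slice}. We get a map $\tilde g$ within $\delta$ of $f'\circ R$. The set $K''$ is a neighbourhood of $\partial D\times M$, so $f'\circ R=f\circ R$ over a collar of $\partial D$ in $D\cap Z$. Let $\xi\colon D\to[0,1]$ be continuous, supported in this collar and equal to $1$ on $\partial D$. Set
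$$w'=\Pi\circ\big(\xi w+(1-\xi)\tilde g\big).$$
Then $\alpha'(z)=(w'_z,A^*\cap M_{z,0})$ is a continuous map $D\to\cR$ extending $\alpha$, and $|w'-f'\circ R|\leq8\delta$.

The formulas \eqref{eq:Gamma}, with $w',f',F'$ in place of $w,f,F$, extend $\Gamma$ to a homotopy over $D$, from $\alpha'$ to $F'|_{D\times M}$. So, in $\cQ(P)$ and relative to $\partial D$, the map $\alpha'$ is homotopic to the union of $\Gamma$ and $\gamma'$. It is therefore homotopic to $\gamma$, and the problem is solved.
\end{proof}

\subsection{Consequences}
Under Theorem~\ref{thm:main}, the inclusion of the smooth maps in $W^{s,p}(M,N)$ corresponds to composition with $N\to P$, since $u\mapsto(u,\emptyset)$ lifts it to $\cR$. The inclusions between Sobolev spaces correspond in the same way to the Postnikov tower.

\begin{corollary}
Let $1\leq sp\leq s'p'<m$, and suppose that $W^{s',p'}(M,N)$ is continuously included in $W^{s,p}(M,N)$. The inclusion is a weak equivalence if, and only if,
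$$\pi_iN=0\quad\text{for }\lfloor sp\rfloor\leq i<\lfloor s'p'\rfloor.$$
In particular, it is one whenever $\lfloor sp\rfloor=\lfloor s'p'\rfloor$.
\end{corollary}

\begin{proof}
Let $P'$ be the Postnikov section attached to $(s',p')$. The identity of $N$ extends to a map $P'\to P$. Condition \eqref{eq:key} for $s'p'$ implies the same condition for $sp$. So the diagram of Theorem~\ref{thm:main} for $(s',p')$ maps to the diagram for $(s,p)$. The inclusion is thus a weak equivalence exactly when $\Map(M,P')\to\Map(M,P)$ is one. This holds if $P'\to P$ is a weak equivalence. Conversely, $P'\to P$ is a retract of that map, by means of constant maps and evaluation at a point.
\end{proof}

\begin{corollary}
Let $M$ be connected, $1\leq sp<m$, $d=\lfloor sp\rfloor$ and $\cW=W^{s,p}(M,N)$.
\begin{enumerate}[\rm(a)]
\item At every base point, $\pi_i\cW=0$ for $i\geq d$.
\item The space $\cW$ is weakly contractible if, and only if, $N$ is $(d-1)$-connected. This always holds for $sp<2$.
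\item If $d=2$, the components of $\cW$ correspond to the conjugacy classes of homomorphisms $\pi_1M\to\pi_1N$. Each is aspherical, and its fundamental group is the centralizer of the image of the homomorphism.
\item If $d\geq3$ and $N$ is $(d-2)$-connected, then $\pi_i\cW\cong H^{d-1-i}(M;\pi_{d-1}N)$ for all $i\geq0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, these are statements about $\Map(M,P)$. Assertion (a) follows from obstruction theory. Assertion (b) holds because $P$ is a retract of $\Map(M,P)$. In (c) and (d), the space $P$ is an Eilenberg--MacLane space $K(\pi_{d-1}N,d-1)$, and the assertions are the classical descriptions of the space of maps into it.
\end{proof}

\end{document}
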